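\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\II}{\mathrm{II}_1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\hE}{\widehat{E}}
\newcommand\inpr[2]{\langle{#1,#2}\rangle}

\begin{document}

\title[Two-sided bases]{Two-sided Bases for Subfactors and Simple $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $\II$ subfactor of finite index has a two-sided Pimsner-Popa basis if and only if it is extremal, which answers a question of Jones. The basis can be chosen orthonormal and made of multiples of mutually orthogonal projections, whose number is bounded by a polynomial in the index. A basis of this form also exists for every expectation of finite index between purely infinite simple $C^*$-algebras in the Cuntz standard form. As a further application of the method, we show that the relative Dixmier averaging for a subfactor of finite index can be made exact with finitely many unitaries.
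\end{abstract}
\maketitle

\section{Introduction}
In \cite{PP}, M. Pimsner and S. Popa showed that an inclusion $M\supset N$ of $\II$ factors of finite Jones index \cite{J83} has a basis: a finite family $\{m_i\}\subset M$ with $a=\sum_i m_iE_N(m_i^*a)$ for all $a\in M$. Y. Watatani \cite{W} built an index theory of $C^*$-algebras on such families. Using the second dual, M. Izumi \cite{I02} proved that for simple $C^*$-algebras their existence follows from the Pimsner-Popa inequality alone. He also showed that in the stable and the purely infinite cases a single element suffices.

A basis describes $M$ as a right $N$-module, and it is called two-sided if it describes $M$ as a left $N$-module as well. The model is a common transversal for the left and the right cosets of a subgroup of finite index. It has been an open question whether every irreducible, or more generally every extremal, subfactor of finite index has a two-sided basis. The question is recorded in \cite[Section 3]{BDLR}, and K. C. Bakshi and V. P. Gupta \cite{BG20}, \cite{BG22} attribute it to V. F. R. Jones. They observed that extremality is necessary, and constructed two-sided bases for regular subfactors and for depth 2 subfactors with simple relative commutant. For regular subfactors, J. Crann, D. W. Kribs, and R. Pereira \cite{CKP} obtained orthonormal bases of unitaries. These constructions depend on the special structure of the inclusion. For a general extremal subfactor, Popa's relative Dixmier property \cite{P99} yields families satisfying the two basis conditions up to an arbitrarily small error in norm, but not an exact solution.

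The main purpose of this paper is to answer the question affirmatively (Theorem \ref{main}). We show that for every extremal subfactor there is a partition of unity $\{p_j\}_{j=1}^K$ in $M$ such that
$$a=[M:N]\sum_{j=1}^Kp_jE_N(p_ja)=[M:N]\sum_{j=1}^KE_N(ap_j)p_j,\quad a\in M.$$
The resulting basis is orthonormal on both sides, and $K$ is bounded by a polynomial in $[M:N]$. No assumption on depth, amenability, or hyperfiniteness is made. We prove the same formula for purely infinite simple $C^*$-algebras in the Cuntz standard form (Theorem \ref{infinite}), and we obtain two-sided bases for all simple $C^*$-algebras without traces (Proposition \ref{traceless}).

In the purely infinite case we use Izumi's one-element basis. It comes from an isometry that compresses the Jones projection $e$ to the scalar $\lambda$, the inverse of the index. Deforming his construction, we see that the compressions of $e-\lambda$ fill a whole ball in the kernel of the dual expectation. This freedom allows us to cancel the error of an approximate average of $e$ exactly. The cancellation is done by a contraction mapping. In the $\II$ case a similar ball comes from the downward basic construction, and for the cancellation we use instead a relative version of the commutator argument of T. Fack and P. de la Harpe \cite{FH}, together with Popa's paving theorem \cite{P23}.

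In the last section we show that every element of $M$ is carried exactly into $N'\cap M$ by a finite average of unitary conjugations from $N$ (Theorem \ref{dixmier}). The approximate statement is the theorem of \cite{P99}, and the exact statement for $N=M$ is due to S. Wen, J. Fang, and Z. Yao \cite{WFY}. Here we have to handle non-normal functionals, and we do so by an argument resembling the proof of the Kishimoto type theorem in \cite[Section 7]{I02}.

\section{Preliminaries}
All inclusions are unital. For a $C^*$-algebra $A$, we write $U(A)$ for its unitary group, and $X_{sa}$ for the set of self-adjoint elements of a subspace $X\subset A$. A partition of unity is a finite family of projections with sum 1, some of which may be zero. A symmetry is a self-adjoint unitary. We set $\zeta_k=\exp(2\pi i/k)$.

\subsection{Bases}
Let $E$ be a conditional expectation from $A$ onto $B$. We say that $E$ has finite index if $E-c\,\Id$ is positive for some $c>0$.

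\begin{definition}
A finite family $\{m_i\}\subset A$ is a \textit{basis} for $E$ if $a=\sum_im_iE(m_i^*a)$ for all $a\in A$. It is \textit{two-sided} if $\{m_i^*\}$ is also a basis. It is \textit{orthonormal} if $E(m_i^*m_j)=\delta_{ij}q_i$ with projections $q_i\in B$.
\end{definition}

In the terminology of \cite{W}, $\{m_i\}$ is a basis when $\{(m_i,m_i^*)\}$ is a quasi-basis. Assume that a basis exists, and recall the following from \cite{W}. The basic construction $A_1$ is the linear span of $AeA$, where the Jones projection $e$ commutes with $B$ and satisfies $eae=E(a)e$. The map $A\ni a\mapsto ae$ is injective, and a family $\{m_i\}$ is a basis if and only if $\sum_im_iem_i^*=1$. There is a bounded positive $A$-bimodule map $\hE:A_1\to A$ with $\hE(aeb)=ab$. The algebra $A_1$ acts on $A$ by $T(a)=\hE(Tae)$, and we have the pull-down identity of \cite{PP}:
\begin{equation}\label{pull}
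Tae=T(a)e,\quad T\in A_1,\; a\in A.
\end{equation}
Hence every positive $T\in A_1$ can be written as
\begin{equation}\label{positive}
T=\sum_iy_iey_i^*,\quad y_i=T^{1/2}(m_i)\in A.
\end{equation}
The index $\hE(1)$ is central in $A$. When it is a scalar, as is the case for simple $A$, we denote it by $\lambda^{-1}$. Then $E_1=\lambda\hE$ is the dual expectation from $A_1$ onto $A$, and $E_1(e)=\lambda$.

As in \cite{I02}, let $\cC_2$ be the class of unital simple purely infinite $C^*$-algebras with $[1]=0$ in $K_0$. It contains the countably decomposable type III factors.

\begin{theorem}[{\cite[Theorem 3.2, Corollary 3.4, Proposition 3.10]{I02}}]\label{izumi}
Assume that $E$ has finite index.
\begin{itemize}
\item[$(1)$] If $A$ or $B$ is simple, then $E$ has a basis.
\item[$(2)$] If $A,B\in\cC_2$, there is an isometry $w\in A$ with $w^*ew=\lambda$.
\end{itemize}
\end{theorem}

In the rest of this subsection, $E$ has a basis and scalar index $\lambda^{-1}$.

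\begin{definition}
A partition of unity $\{p_j\}_{j=1}^K$ in $A$ is \textit{basic} if $p_jep_j=\lambda p_j$ for all $j$.
\end{definition}

\begin{lemma}\label{basic}
Let $\{p_j\}_{j=1}^K$ be a basic partition. Then $\{\lambda^{-1/2}p_j\}_{j=1}^K$ is a two-sided orthonormal basis. Moreover, for the unitary $u=\sum_j\zeta_K^jp_j$, the family $\{(K\lambda)^{-1/2}u^k\}_{k=1}^K$ is a two-sided basis.
\end{lemma}

\begin{proof}
We have $K^{-1}\sum_ku^keu^{-k}=\sum_jp_jep_j=\lambda$. Thus both families are bases, and both are closed under taking adjoints. Since $\lambda^{-1/2}p_je$ is a partial isometry, $\lambda^{-1}E(p_j)e$ is a projection, and hence so is $\lambda^{-1}E(p_j)$. Finally, $E(p_ip_j)=0$ for $i\neq j$.
\end{proof}

The next lemma is the standard way to turn an average into a compression.

\begin{lemma}\label{fourier}
Let $\{f_{kl}\}_{k,l=1}^K\subset B$ be matrix units with $\sum_kf_{kk}=1$. Assume that $u_1,\dots,u_K\in U(A)$ commute with them and satisfy $K^{-1}\sum_ku_keu_k^*=\lambda$. Then there is a basic partition with $K$ members.
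\end{lemma}

\begin{proof}
We set $U=\sum_ku_kf_{kk}$ and $g_j=K^{-1}\sum_{k,l}\zeta_K^{j(k-l)}f_{kl}$. Then $U$ is a unitary, $\{g_j\}_{j=1}^K$ is a partition of unity, and $g_jf_{kk}g_j=K^{-1}g_j$. As $e$ commutes with the matrix units, we get
$$g_jUeU^*g_j=\sum_ku_keu_k^*\,g_jf_{kk}g_j=\lambda g_j.$$
Thus $\{U^*g_jU\}_{j=1}^K$ is basic.
\end{proof}

\subsection{Averages}
For an inclusion $Q\supset P$ and $x\in Q$, we set
$$D_k(x)=\Big\{\frac1k\sum_{i=1}^ku_ixu_i^*;\;u_i\in U(P)\Big\},\qquad D(x)=\bigcup_{k\geq1}D_k(x).$$
No closure is taken. If $y\in D_k(x)$, then $D_l(y)\subset D_{kl}(x)$. The arithmetic mean of $l$ elements of $D_k(x)$ lies in $D_{kl}(x)$. In particular, $D(x)$ is closed under convex combinations with rational coefficients. For a partition of unity $\{p_i\}_{i=1}^k$ in $P$, we have $\sum_ip_ixp_i\in D_k(x)$, as one sees by using the powers of $\sum_i\zeta_k^ip_i$.

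\subsection{Subfactors}\label{subfactors}
Let $Q\supset P$ be $\II$ factors with trace $\tau$, and let $n$ be an integer with $[Q:P]\leq n$. By \cite{PP}, the trace preserving expectation $E$ onto $P$ has an orthonormal basis with at most $n$ members, and $y\leq nE(y)$ for $y\geq0$. The basic construction $Q_1$ is the commutant of the right action of $P$ on $L^2(Q)$. It is a $\II$ factor, and $P'\cap Q_1$ is finite dimensional.

We denote by $x^\natural$ the image of $x\in Q$ under the trace preserving expectation onto $P'\cap Q$. Then $(ax)^\natural=(xa)^\natural$ for $a\in P$. For a non-zero projection $q\in P$, the inclusion $qQq\supset qPq$ has the same index, and its relative commutant is $(P'\cap Q)q$. The expectation onto the latter sends $y\in qQq$ to $\tau(q)^{-1}y^\natural q$. Thus the condition $y^\natural=0$ has the same meaning in $Q$ and in $qQq$.

\begin{theorem}[Popa \cite{P99}, \cite{P23}]\label{popa}
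For $\varepsilon>0$, let
$$r(\varepsilon)=\lceil16\varepsilon^{-2}\rceil\,\lceil4n\varepsilon^{-2}\rceil.$$
For every $x\in Q$, there is a partition of unity $\{p_i\}_{i=1}^{r(\varepsilon)}$ in $P$ with
$$\Big\|\sum_ip_ixp_i-x^\natural\Big\|\leq\varepsilon\|x-x^\natural\|.$$
In particular, $x^\natural$ is in the norm closure of $D(x)$.
\end{theorem}

By a sub-bimodule of $Q$ we mean a linear subspace $W$ with $PWP\subset W$. No closedness is assumed.

\begin{lemma}\label{bimodule}
Let $W$ be a sub-bimodule of $Q$.
\begin{itemize}
\item[$(1)$] There is a projection $F\in P'\cap Q_1$ with $W=F(Q)$. In particular, $W$ is norm closed.
\item[$(2)$] For each non-zero projection $q\in P$, there are contractions $b_1,\dots,b_n\in qWq$ such that every $y\in qWq$ has the form $\sum_ja_jb_j$ with $a_j\in qPq$ and $\|a_j\|\leq n\|y\|$.
\end{itemize}
\end{lemma}

\begin{proof}
(1). Let $F\in P'\cap Q_1$ be the projection onto the closure of $W$ in $L^2(Q)$. Then $W\subset F(Q)$, and $\xi e\xi^*\in FQ_1F$ for $\xi\in W$. If a projection in $P'\cap Q_1$ is orthogonal to $E_{P'\cap Q_1}(\xi e\xi^*)$, then it annihilates $\xi$. Since $P'\cap Q_1$ is finite dimensional, there is therefore a finite sum $T_0=\sum_l\xi_le\xi_l^*$, $\xi_l\in W$, whose expectation onto $P'\cap Q_1$ is invertible in $FQ_1F$. By Theorem \ref{popa} for $Q_1\supset P$, some $T\in D(T_0)$ is invertible in $FQ_1F$. It has the form $\sum_k\eta_ke\eta_k^*$ with $\eta_k\in W$. For $y\in F(Q)$, we get
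$$y=T(T^{-1}(y))=\sum_k\eta_kE(\eta_k^*T^{-1}(y))\in W.$$

(2). Let $\{m_j\}_{j=1}^n$ be an orthonormal basis for $qQq\supset qPq$, with zeros added if necessary. Then $\|m_j\|^2\leq n$. Since $\|aF(m_j^*)\|_2\leq\|am_j^*\|_2$ for all $a\in P$, we have $E(F(m_j^*)F(m_j^*)^*)\leq E(m_j^*m_j)\leq1$, and so $\|F(m_j^*)\|^2\leq n$. For $y\in qWq$, applying $F$ to $y=\sum_jE(ym_j)m_j^*$ gives $y=\sum_jE(ym_j)F(m_j^*)$. We can take $b_j=n^{-1/2}F(m_j^*)$ and $a_j=n^{1/2}E(ym_j)$.
\end{proof}

\section{The infinite case}
We treat infinite $C^*$-algebras first, because the mechanism of the proof is most visible there.

\subsection{The purely infinite case}
Let $A,B\in\cC_2$, and let $E:A\to B$ be a conditional expectation of finite index. We fix an isometry $w$ as in Theorem \ref{izumi}, (2), and set
$$x=e-\lambda,\qquad X=(\ker E_1)_{sa}.$$
Then $x\in X$, $\|x\|\leq1$, and $w^*xw=0$.

\begin{lemma}\label{deform}
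There are $\rho>0$ and a Lipschitz map $y\mapsto u(y)$ from the closed $\rho$-ball of $X$ into $U(A)$ such that
$$w^*u(y)^*xu(y)w=\lambda y.$$
\end{lemma}

\begin{proof}
For $y\in X$ with $\|y\|<1$, we set $w(y)=\hE(ew(1+y)^{1/2})\in A$. The adjoint of \eqref{pull} gives $ew(y)=ew(1+y)^{1/2}$, and so
$$w(y)^*ew(y)=\lambda(1+y).$$
Applying $E_1$, we see that $w(y)$ is an isometry. Hence $w(y)^*xw(y)=\lambda y$. Let
$$z(y)=w(y)w^*+(1-w(y)w(y)^*)(1-ww^*).$$
It depends smoothly on $y$, and $z(0)=1$. Thus on a small ball, $u(y)=z(y)|z(y)|^{-1}$ is a unitary depending on $y$ in a Lipschitz manner. Since $z(y)^*z(y)w=w$, we get $u(y)w=z(y)w=w(y)$.
\end{proof}

\begin{theorem}\label{infinite}
Let $A\supset B$ be an inclusion of $C^*$-algebras in $\cC_2$. Then every conditional expectation from $A$ onto $B$ of finite index admits a basic partition. In particular, it has a two-sided orthonormal basis.
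\end{theorem}

\begin{proof}
If $w$ is a unitary, then $e=\lambda$ and $\{1\}$ is basic. Otherwise $1-ww^*$ is a non-zero projection of class zero in $K_0(A)$, and by \cite{C81} there is an isometry $t_0\in A$ with $t_0t_0^*=1-ww^*$. For the same reason, for each $k$ there are isometries $s_1,\dots,s_k\in A$ with $\sum_js_js_j^*=1$.

We set $x(y)=u(y)^*xu(y)\in X$, and consider the map
$$y\longmapsto-\frac1{\lambda k}\sum_{j=1}^ks_jt_0^*x(y)t_0s_j^*$$
from the closed $\rho$-ball of $X$ into $X$. Its values have norm at most $(\lambda k)^{-1}$, and its Lipschitz constant is $(\lambda k)^{-1}$ times that of $y\mapsto t_0^*x(y)t_0$. For large $k$, it is a strict contraction of the ball into itself. Let $y$ be its fixed point, and set $z=t_0^*x(y)t_0$ and $t_j=ws_j$ for $1\leq j\leq k$. Then $t_0,\dots,t_k$ are isometries whose range projections add up to 1. Compressing $x(y)$ by the partition $\{t_0t_0^*,ww^*\}$, we get
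$$t_0zt_0^*+\lambda wyw^*=t_0zt_0^*-\frac1k\sum_{j=1}^kt_jzt_j^*\in D_2(x),$$
where averages are taken over $U(A)$. The average of this element over the powers of the unitary $\sum_jt_{j+1}t_j^*$, with indices modulo $k+1$, is zero. Therefore, for $K=2(k+1)$, there are $u_1,\dots,u_K\in U(A)$ with $K^{-1}\sum_iu_ieu_i^*=\lambda$.

We choose isometries $v_1,\dots,v_K\in B$ with $\sum_lv_lv_l^*=1$. They commute with $e$. Thus Lemma \ref{fourier} applies to the matrix units $v_lv_m^*$ and the unitaries $\sum_lv_lu_iv_l^*$. The last assertion follows from Lemma \ref{basic}.
\end{proof}

\subsection{Algebras without traces}
If we only ask for a two-sided basis, much less is needed.

\begin{proposition}\label{traceless}
Let $E$ be a conditional expectation from $A$ onto $B$ of finite index. Assume that $A$ or $B$ is simple, and that $B$ has no tracial state. Then $E$ has a basis consisting of self-adjoint elements.
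\end{proposition}

\begin{proof}
By Theorem \ref{izumi}, (1), there is a basis $\{m_i\}$. On the ball
$$\Sigma=\{T\in(A_1)_{sa};\;\|T-1\|\leq1/2\},$$
we define $y_i(T)=T^{1/2}(m_i)$ and $G_0(T)=\sum_iy_i(T)^*ey_i(T)$. The map $G_0$ is bounded and Lipschitz.

Since $B$ has no tracial state, there is a finite family $\{b_j\}\subset B$ with $\sum_jb_j^*b_j=1$ and $\|\sum_jb_jb_j^*\|<1$ \cite[Lemma 2.1]{H}. Passing to products of these elements, we can make the last norm as small as we like. Then $T\mapsto1-\sum_jb_jG_0(T)b_j^*$ is a strict contraction of $\Sigma$ into itself. Let $T$ be its fixed point, and $x_{ij}=y_i(T)b_j^*$. By \eqref{positive},
$$\sum_{i,j}\big(x_{ij}ex_{ij}^*+x_{ij}^*ex_{ij}\big)=T+\sum_jb_jG_0(T)b_j^*=1.$$
For self-adjoint $a,b\in A$ and $c=a+ib$, we have $cec^*+c^*ec=2aea+2beb$. Hence the real and the imaginary parts of the elements $\sqrt2x_{ij}$ form a basis.
\end{proof}

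\section{The type $\II$ case}
In the presence of a trace, we can no longer make an element small by spreading it over orthogonal copies of the unit. We replace the contraction mapping by a linear argument. In the first two subsections we keep the notation of Subsection \ref{subfactors}, and we set
$$R=8r(1/4)+24.$$

\subsection{Odd elements}
We call $y\in Q_{sa}$ \textit{odd} if $sys=-y$ for some symmetry $s\in P$. In this case $y^\natural=0$. There are two basic examples.
\begin{itemize}
\item[(a)] If $f,g\in P$ are orthogonal projections and $z\in fQg$, then $z+z^*$ is odd, with $s=1-2f$. Its norm is $\|z\|$.
\item[(b)] If $v\in P$ is a partial isometry with $f=v^*v$ orthogonal to $g=vv^*$, and $a\in(fQf)_{sa}$, then $a-vav^*$ is odd, with $s=v+v^*+1-f-g$. Its norm is $\|a\|$.
\end{itemize}
The proof of the next lemma follows the scheme of \cite{FH}.

\begin{lemma}\label{odd}
Let $W=W^*$ be a sub-bimodule of $Q$, and let $y\in W_{sa}$ satisfy $y^\natural=0$. Then $y$ is a sum of $R$ elements of $W_{sa}$ of norm at most $2\|y\|$, each of which anticommutes with a symmetry of $P$ of trace zero.
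\end{lemma}

\begin{proof}
We write $r=r(1/4)$, and choose mutually orthogonal projections $q_k\in P$ with $\tau(q_k)=2^{-k}$, $k\geq1$. First we remove the off-diagonal part of $y$ with respect to $q_1$, and move $(1-q_1)y(1-q_1)$ into $q_1Wq_1$ as in (b). This gives $y_1\in(q_1Wq_1)_{sa}$ with $\|y_1\|\leq2\|y\|$, such that $y-y_1$ is a sum of two odd elements of $W$ of norm at most $\|y\|$. In particular, $y_1^\natural=0$.

Suppose that $y_k\in(q_kWq_k)_{sa}$ with $y_k^\natural=0$ is given. By Theorem \ref{popa} for $q_kQq_k\supset q_kPq_k$, there are projections $p_1,\dots,p_r\in P$ with sum $q_k$ such that $y_k'=\sum_ip_iy_kp_i$ has norm at most $\|y_k\|/4$. The difference $y_k-y_k'$ is the sum of the $r-1$ elements of type (a) given by $z=p_iy_k(p_{i+1}+\cdots+p_r)$. We write $q_k=f+f'$ with $\tau(f)=\tau(f')$, choose partial isometries $v,v'\in P$ from $f$ and $f'$ onto $q_{k+1}$, and set
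$$y_{k+1}=vy_k'v^*+v'y_k'v'^*\in(q_{k+1}Wq_{k+1})_{sa}.$$
Then $\|y_{k+1}\|\leq\|y_k\|/2$, and $y_k'-y_{k+1}$ is the sum of one element of type (a) and two of type (b). Hence $y_{k+1}^\natural=0$, and we have
$$y_k-y_{k+1}=\sum_{i=1}^{r+2}t_{k,i},\qquad\|t_{k,i}\|\leq\|y_k\|.$$
Here $t_{k,i}\in W_{sa}$ is supported by $q_k+q_{k+1}$, and it anticommutes with a symmetry $s_{k,i}$ of $(q_k+q_{k+1})P(q_k+q_{k+1})$.

Fix $i$, and let $k$ run over the positive integers of a given parity. The projections $q_k+q_{k+1}$ are then mutually orthogonal. Thus $\sum_kt_{k,i}$ converges in norm to an element of $W$ of norm at most $2\|y\|$. It anticommutes with the strong sum $\sum_ks_{k,i}$, extended by the identity on the complement of its support. Since $y_1=\sum_k(y_k-y_{k+1})$, we have written $y$ as a sum of $2r+6$ odd elements of $W$ of norm at most $2\|y\|$.

Finally, let $t$ be one of these, and let it anticommute with $2f-1$. We write $f=f_1+f_2$ and $1-f=g_1+g_2$ with $\tau(f_1)=\tau(f_2)$ and $\tau(g_1)=\tau(g_2)$. Then $t$ is the sum of the four elements $f_itg_j+g_jtf_i$. Each of them anticommutes with the corresponding symmetry $2(f_i+g_{3-j})-1$, which has trace zero.
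\end{proof}

\subsection{A criterion for exact averaging}

\begin{proposition}\label{criterion}
Let $W=W^*$ be a sub-bimodule of $Q$, and let $x\in W_{sa}$ satisfy $\|x\|\leq1$ and $x^\natural=0$. Let $p\in P$ be a projection of trace $1/L$ for an integer $L\geq2$, and let $\delta>0$. Assume that
\begin{equation}\label{ball}
\{y\in(pWp)_{sa};\;\|y\|\leq\delta\}\subset pD(x)p.
\end{equation}
Then $0\in D(x)$. If \eqref{ball} holds with $D_k(x)$ in place of $D(x)$, then $0\in D_K(x)$, where
$$K=4nkRL^2\,r\Big(\frac{\delta}{2n^2RL}\Big).$$
\end{proposition}

\begin{proof}
We prove the second statement. The first one follows by omitting the subscripts of $D$ throughout. Note that $D(x)\subset W_{sa}$, and that all its elements $x'$ satisfy $\|x'\|\leq1$ and $x'^\natural=0$.

We write $p=p_1+p_2$ with $\tau(p_1)=\tau(p_2)$. We apply Lemma \ref{bimodule}, (2) to $p_1$, and multiply on the right by a partial isometry of $P$ from $p_2$ onto $p_1$. This gives contractions $b_1,\dots,b_n\in p_1Wp_2$ such that every $z\in p_1Wp_2$ has the form $\sum_ja_jb_j$ with $a_j\in p_1Pp_1$ and $\|a_j\|\leq n\|z\|$. By \eqref{ball}, followed by compression with $\{p,1-p\}$, there are $y_j\in((1-p)W(1-p))_{sa}$ such that
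$$x_j=\delta(b_j+b_j^*)+y_j\in D_{2k}(x).$$
We set $y_0=n^{-1}\sum_jy_j$. This element stays fixed in what follows.

We first claim that
\begin{equation}\label{step1}
y_0+z+z^*\in D_{4nk}(x),\quad z\in p_1Wp_2,\;\|z\|\leq\delta/n^2.
\end{equation}
Indeed, we have $z=(\delta/n)\sum_jc_jb_j$ with contractions $c_j\in p_1Pp_1$. In a finite von Neumann algebra every contraction is the mean of two unitaries, and so $c_j=(u_j+u_j')/2$ with $u_j,u_j'\in U(p_1Pp_1)$. Conjugation by $u_j+1-p_1$ takes $x_j$ to $\delta(u_jb_j+b_j^*u_j^*)+y_j$, and similarly for $u_j'$. The mean of these $2n$ elements is $y_0+z+z^*$, which proves the claim. Taking $z=0$, we also get $\|y_0\|\leq1$ and $y_0^\natural=0$.

Let $\eta=\delta/(2n^2R)$. Next we claim that
\begin{equation}\label{step2}
y_0+y\in D_{4nkR}(x),\quad y\in(pWp)_{sa},\;y^\natural=0,\;\|y\|\leq\eta.
\end{equation}
By Lemma \ref{odd} for $pQp\supset pPp$, the element $y$ is the mean of $R$ elements $t_i\in(pWp)_{sa}$ with $\|t_i\|\leq\delta/n^2$, each anticommuting with a symmetry of $pPp$ of trace zero. Such a symmetry is conjugate to $p_1-p_2$ in $pPp$. Hence $t_i=v(z+z^*)v^*$ for some $v\in U(pPp)$ and some $z$ as in \eqref{step1}. Since $v+1-p$ commutes with $y_0$, we get $y_0+t_i\in D_{4nk}(x)$. Taking the mean over $i$ proves \eqref{step2}.

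Now we apply Theorem \ref{popa} to $y_0$ in the corner given by $1-p$, with $\varepsilon=\eta/L$. We get projections with sum $1-p$ that compress $y_0$ to an element $y_0'\in W_{sa}$ with $\|y_0'\|\leq\eta/L$ and $y_0'^\natural=0$. Adding $p$ to one of these projections, we obtain
$$y_0'+y\in D_{4nkR\,r(\eta/L)}(x)$$
for every $y$ as in \eqref{step2}.

Let $\{f_{ij}\}_{i,j=1}^L$ be matrix units in $P$ with $f_{11}=p$. We choose
$$y=-\sum_{j=1}^Lf_{1j}y_0'f_{j1}.$$
It lies in $(pWp)_{sa}$, and it satisfies $\|y\|\leq\eta$ and $y^\natural=-y_0'^\natural=0$. Averaging over the $L^2$ Weyl unitaries of the matrix algebra takes an element $T\in Q$ to
$$\frac1L\sum_{i=1}^Lf_{i1}\Big(\sum_{j=1}^Lf_{1j}Tf_{j1}\Big)f_{1i}\in D_{L^2}(T).$$
For $T=y_0'+y$, the inner sum vanishes. Therefore $0\in D_K(x)$.
\end{proof}

To verify \eqref{ball}, we use the following lemma.

\begin{lemma}\label{dilation}
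Let $x\in Q$, and let $p,q\in P$ be non-zero projections with $\tau(p)\leq\tau(q)$. Let $a\in pP$ be a contraction with $aq=0$. Then there is a contraction $b\in pPq$ such that
$$axa^*+\frac1k\sum_{i=1}^kbu_i(qxq)u_i^*b^*\in pD_{2k}(x)p$$
for all $k$ and all $u_1,\dots,u_k\in U(qPq)$.
\end{lemma}

\begin{proof}
We take $v\in P$ with $vv^*=p$ and $v^*v\leq q$, and set $b=(p-aa^*)^{1/2}v$. The elements $v_{i,\pm}=a\pm bu_i$ satisfy $v_{i,\pm}v_{i,\pm}^*=p$. Since $P$ is finite, each of them has the form $pu$ with $u\in U(P)$. The mean of the $2k$ elements $v_{i,\pm}xv_{i,\pm}^*$ is the element in the statement.
\end{proof}

\subsection{Existence of two-sided bases}
Let $M\supset N$ be $\II$ factors with $\lambda^{-1}=[M:N]<\infty$, and let $M_1$ be the basic construction with Jones projection $e$. Bases are taken with respect to the trace preserving expectation $E_N$. The dual expectation is the trace preserving expectation $E_M$ from $M_1$ onto $M$. The subfactor is \textit{extremal} if $E_{M'\cap M_1}(e)=\lambda$ (see \cite[Section 4]{PP}). Every irreducible subfactor is extremal.

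\begin{theorem}\label{main}
For each integer $n\geq2$ there is an integer $K(n)$, with $K(n)=O(n^{30})$, such that the following conditions are equivalent for every inclusion $M\supset N$ of $\II$ factors with $[M:N]\leq n$.
\begin{itemize}
\item[$(1)$] $M\supset N$ is extremal.
\item[$(2)$] There is a basic partition in $M$ with $K(n)$ members.
\item[$(3)$] There is a two-sided orthonormal basis.
\item[$(4)$] There is a two-sided basis consisting of scalar multiples of unitaries.
\item[$(5)$] There is a two-sided basis.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma \ref{basic}, (2) implies (3) and (4), and each of these implies (5). The implication from (5) to (1) is known \cite{BG20}, \cite{BG22}, and we include the short proof. If $\{m_i\}$ is two-sided, then $\sum_im_i^*em_i=1$ and $\sum_im_im_i^*=\lambda^{-1}$. For $c\in M'\cap M_1$, we get
$$\tau(c)=\sum_i\tau(cm_i^*em_i)=\sum_i\tau(cem_im_i^*)=\lambda^{-1}\tau(ce),$$
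which is (1).

Assume (1). We apply Proposition \ref{criterion} with
$$P=M,\quad Q=M_1,\quad W=\ker E_M,\quad x=e-\lambda.$$
Extremality says that $x^\natural=0$. We take a projection $p\in M$ of trace $1/(2n)$.

By the downward basic construction \cite[Lemma 3.1.8]{J83}, there is a projection $e_0\in M$ with $\tau(e_0)=\lambda$ and $e_0ee_0=\lambda e_0$. Thus $e_0xe_0=0$. Let $a\in pM$ be a contraction. Its right support $s$ has trace at most $1/(2n)$, and so $q=e_0\wedge(1-s)$ has trace at least $\lambda-1/(2n)\geq\tau(p)$. Since $aq=0$ and $qxq=0$, Lemma \ref{dilation} gives
\begin{equation}\label{axa}
axa^*\in pD_2(x)p.
\end{equation}

Now let $y\in(pWp)_{sa}$ with $\|y\|\leq1$. Then $p+y\geq0$. By \eqref{positive}, there are $y_1,\dots,y_n\in M$ with $p+y=\sum_iy_iey_i^*$. Applying $E_M$, we get $p=\lambda\sum_iy_iy_i^*$. Hence the elements $a_i=\lambda^{1/2}y_i$ are contractions in $pM$, and $y=\sum_iy_ixy_i^*$. From \eqref{axa} we obtain
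$$\frac\lambda n\,y=\frac1n\sum_{i=1}^na_ixa_i^*\in pD_{2n}(x)p.$$
As $\lambda\geq1/n$, condition \eqref{ball} holds with $L=k=2n$ and $\delta=n^{-2}$. Therefore $0\in D_K(x)$ for
$$K=K(n)=32n^4R\,r\Big(\frac1{4n^5R}\Big).$$
Since $R=O(n)$ and $r(\varepsilon)=O(n\varepsilon^{-4})$, we have $K(n)=O(n^{30})$. We have shown that for every extremal subfactor of index at most $n$, the scalar $\lambda$ is the mean of $K(n)$ conjugates of $e$ by unitaries of $M$.

The number $K=K(n)$ does not depend on the subfactor, and this allows us to choose the matrix units first. Let $\{f_{kl}\}_{k,l=1}^K$ be matrix units in $N$ with $\sum_kf_{kk}=1$, and let $N^0\subset M^0\subset M_1^0$ be their relative commutants in $N$, $M$, and $M_1$. Then $M_1^0$ is the basic construction for $M^0\supset N^0$, with the same Jones projection $e$, and $(M^0)'\cap M_1^0=M'\cap M_1$. Thus $M^0\supset N^0$ is extremal of index $\lambda^{-1}$. By what we have just shown, there are $u_1,\dots,u_K\in U(M^0)$ with $K^{-1}\sum_ku_keu_k^*=\lambda$. Now Lemma \ref{fourier} gives (2).
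\end{proof}

\begin{remark}
(1) Since non-extremal subfactors exist, the assumption on traces in Proposition \ref{traceless} cannot be omitted.

(2) For a basic partition, the projections $\lambda^{-1}E_N(p_j)$ add up to $\lambda^{-1}$. Hence the partition has at least $[M:N]$ members. If it has exactly $[M:N]$ members, the unitaries in Lemma \ref{basic} form an orthonormal basis. Our value of $K(n)$ is much larger. In particular, Theorem \ref{main} does not settle Popa's question \cite{P23b} whether every irreducible subfactor of integer index has an orthonormal basis of unitaries.
\end{remark}

\section{An exact Dixmier type theorem}
We return to the notation of Subsection \ref{subfactors}. Our goal is to show that $x^\natural\in D(x)$ for every $x\in Q$. We obtain \eqref{ball} by a separation argument, and the separating functional need not be normal. Thus we must regard $Q\supset P$ as an inclusion of simple $C^*$-algebras and allow arbitrary representations.

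In \cite[Theorem 7.5]{I02}, a positivity relation in a representation is refuted by realizing a basic construction in that representation. The next lemma has a similar proof, which uses a basis to carry $Q_1$ into the representation.

\begin{lemma}\label{functional}
Let $x\in Q_{sa}$ satisfy $x^\natural=0$, and let $\varphi$ be a bounded hermitian functional on $Q$. If $\varphi(axa^*)\geq0$ for all $a\in P$, then $\varphi(axb)=0$ for all $a,b\in P$.
\end{lemma}

\begin{proof}
Taking the direct sum of the GNS representations of the positive and the negative parts of $\varphi$, we get a representation $\pi$ of $Q$, a vector $\Omega$, and a symmetry $S\in\pi(Q)'$ with $\varphi(y)=\inpr{S\pi(y)\Omega}{\Omega}$. Let $H$ be the closure of $\pi(P)\Omega$, and let $\Theta(y)\in\B(H)$ be the compression of $S\pi(y)$ to $H$. Then $\Theta$ is a bounded $*$-preserving $P$-bimodule map, where $P$ acts on $H$ through $\pi$. The assumption says that $\Theta(x)\geq0$, and we have to show that $\Theta(x)=0$.

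Let $\{m_i\}$ be a basis for $Q\supset P$. We define a bounded linear map $\Theta_1:Q_1\to\B(H)$ by
$$\Theta_1(T)=\sum_i\Theta(T(m_i))\Theta(m_i^*).$$
For $y,y'\in Q$, we have
$$\Theta_1(yey')=\sum_i\Theta(y)\Theta(E(y'm_i)m_i^*)=\Theta(y)\Theta(y').$$
Hence $\Theta_1$ is a $P$-bimodule map, and it is positive by \eqref{positive}.

Let $z=E_{P'\cap Q_1}(xex)$, and let $\varepsilon>0$. Applying Theorem \ref{popa} first to $Q_1\supset P$ and then to $Q\supset P$, we find a finite average $\Phi$ of conjugations by unitaries of $P$ such that $\|\Phi(xex)-z\|<\varepsilon$ and $\|\Phi(x)\|<\varepsilon$. Since $\Theta_1(xex)=\Theta(x)^2\leq\|\Theta(x)\|\Theta(x)$, we have
$$0\leq\Theta_1(\Phi(xex))\leq\|\Theta(x)\|\,\Theta(\Phi(x)).$$
Letting $\varepsilon\to0$, we obtain $\Theta_1(z)=0$.

The support of $z$ lies in $P'\cap Q_1$, and so it dominates the support of $xex$. Since $z$ has finite spectrum, $xex\leq Cz$ for some $C>0$. Therefore $\Theta(x)^2\leq C\Theta_1(z)=0$.
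\end{proof}

\begin{lemma}\label{interior}
Let $x\in Q_{sa}$ satisfy $(ax)^\natural=0$ for all $a\in P$. Let $W$ be the sub-bimodule generated by $x$, and let $p\in P$ be a projection of trace $1/2$. Then $pD(x)p$ is a neighborhood of $0$ in $X=(pWp)_{sa}$.
\end{lemma}

\begin{proof}
By Lemma \ref{bimodule}, $X$ is a real Banach space. Every $y\in W$ satisfies $y^\natural=0$, and so $W\cap P'=\{0\}$.

We first show that $pD(x)p$ contains a non-empty open subset of $X$. Let
$$\cS=\{(1-p)uxu^*p;\;u\in U(P)\}.$$
Let $W_0\subset W$ be the sub-bimodule generated by $\cS$, and let $F_0$ be the corresponding projection from Lemma \ref{bimodule}, (1). If $f\in P$ is a projection of trace $1/2$, both $f$ and $1-f$ are conjugate to $p$. Hence $xf-fx\in W_0$, that is, $x-F_0(x)$ commutes with $f$. Such projections generate $P$, and so $x-F_0(x)\in W\cap P'=\{0\}$. Thus $W_0=W$.

The set $\cS$ is invariant under right multiplication by $U(pPp)$. Therefore $pWp$ is the linear span of $pP(1-p)\cS$. By Lemma \ref{bimodule}, (2), there are finitely many conjugates $x_1,\dots,x_J\in D_1(x)$ such that
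$$pWp=\sum_{j=1}^JpP(1-p)x_jp.$$
We define a smooth map $\Psi:(pP(1-p))^J\to X$ of real Banach spaces by
$$\Psi(c_1,\dots,c_J)=\frac1J\sum_{j=1}^Jp\exp(c_j-c_j^*)\,x_j\exp(c_j^*-c_j)\,p.$$
Its derivative at $0$ is $(c_j)_j\mapsto J^{-1}\sum_j(c_jx_jp+px_jc_j^*)$, which is surjective. By Graves' theorem \cite{G}, a $C^1$-map between Banach spaces with surjective derivative at a point covers a neighborhood of its value there. Hence $pD(x)p$ contains a non-empty open set $O\subset X$.

Let $Z$ be the norm closure of $pD(x)p$. It is convex. We show that $0$ is an interior point of $Z$. If $a\in pP$ is a contraction, there is a projection $q\in P$ of trace $1/2$ with $aq=0$. Since $(qxq)^\natural=0$, Theorem \ref{popa} and Lemma \ref{dilation} give $axa^*\in Z$. Suppose that $0$ is not an interior point. As $Z$ has non-empty interior, there is a non-zero bounded real functional $\varphi$ on $X$ with $\varphi\geq0$ on $Z$. We extend it to a bounded hermitian functional on $Q$ satisfying $\varphi(y)=\varphi(pyp)$. Then $\varphi(axa^*)\geq0$ for all $a\in P$. By Lemma \ref{functional}, $\varphi$ vanishes on $W$, which is a contradiction.

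It remains to see that every interior point $y$ of $Z$ belongs to $pD(x)p$. We fix $o\in O$, and choose a rational $t\in(0,1)$ so small that $(1-t)^{-1}(y-to)\in Z$. If $c\in pD(x)p$ is close enough to this element, then $o'=t^{-1}(y-(1-t)c)\in O$. Thus $y=to'+(1-t)c\in pD(x)p$.
\end{proof}

We use the following theorem of \cite{WFY}. For finitely many elements $a_l$ of a $\II$ factor $P$, there is a partition of unity $\{p_i\}$ in $P$ such that $p_ia_lp_i=\tau(a_l)p_i$ for all $i$ and $l$.

\begin{theorem}\label{dixmier}
Let $Q\supset P$ be an inclusion of $\II$ factors of finite index, and let $x_1,\dots,x_m\in Q$. Then there are unitaries $u_1,\dots,u_K\in P$ such that
$$\frac1K\sum_{k=1}^Ku_kx_ju_k^*=E_{P'\cap Q}(x_j),\quad 1\leq j\leq m.$$
\end{theorem}

\begin{proof}
Averages fix $P'\cap Q$ pointwise and do not change $x^\natural$. Thus we can treat the real and the imaginary parts of the elements $x_j-x_j^\natural$ one after another. It suffices to show that $0\in D(x)$ for $x\in Q_{sa}$ with $\|x\|\leq1$ and $x^\natural=0$.

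Let $\{c_l\}$ be a linear basis of $P'\cap Q$. The elements $a_l=E(xc_l)\in P$ have trace zero, and so there is a partition of unity $\{p_i\}$ in $P$ with $p_ia_lp_i=0$ for all $i$ and $l$. Then $x'=\sum_ip_ixp_i\in D(x)$ satisfies $E(x'c)=0$ for all $c\in P'\cap Q$. This implies that $(ax')^\natural=0$ for all $a\in P$. By Lemma \ref{interior} and Proposition \ref{criterion} with $L=2$, we get $0\in D(x')\subset D(x)$.
\end{proof}

\begin{remark}
In contrast to Theorem \ref{main}, the number $K$ here cannot be bounded in terms of the index and $m$. Indeed, if a non-zero projection $q\in P$ satisfies $\tau(q)1\in D_K(q)$, then comparing supports gives $K\tau(q)\geq1$.
\end{remark}

\end{document}
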